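\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\pf}{\noindent\textbf{Proof}\ \ }
\newcommand{\epf}{\ \ $\blacksquare$\medskip}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tBox}{\widetilde\Box}

\begin{document}
\title{{\bf Nonlinear normal modes of anti-de Sitter spacetime}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spherically symmetric Einstein equations with negative
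cosmological constant and a real massless scalar field have time--periodic,
non stationary solutions arbitrarily close to anti-de Sitter spacetime. In
dimension $3+1$ they bifurcate from every linear normal mode, and in dimension
$4+1$ from the fundamental one. Maliborski and Rostworowski predicted these
solutions in 2013 from formal and numerical computations. Our solutions have
any prescribed finite smoothness, and their amplitudes form a set of Hausdorff
dimension one. We find them by blowing up a non degenerate critical point of
the quartic Hamiltonian on the resonance space. The quasilinear small divisor
problem is solved by prescribing the rotation number of the radial light rays
and leaving the frequency as an unknown.
\end{abstract}

\section{Introduction}

A classical question about a Hamiltonian system is whether the linear
oscillations around a stable equilibrium survive the nonlinear terms. In finite
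dimensions it is answered by the theorems of Liapounov,
Weinstein~\cite{We}, and Moser~\cite{Mo}. Ortega~\cite{Or} extended these
theorems to relative periodic orbits by the following procedure. One restricts
the first non radial term of the Hamiltonian to a level set of the quadratic
conserved quantities in the resonance space. The Lagrange multipliers at its
critical points give the corrections to the frequencies. The non degenerate
critical points are then continued to true solutions by blowing up the
amplitude.

We apply this procedure to the Einstein equations with a real massless scalar
field $\phi$ in dimension $d+1$, $d\geq3$. We take $\Lambda=-d(d-1)/2$,
$8\pi G=d-1$, and the spherically symmetric metric
\[
\frac1{\cos^2x}\left(-AN^2dt^2+A^{-1}dx^2+\sin^2x\,g_{S^{d-1}}\right),
\qquad 0\le x<\pi/2 .
\]
Set $\mu=\tan^{d-1}x$, $w=\sin x\cos x$, $b=d-2\cos^2x$, and let $c=AN$ be the
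radial speed of light. With dots and primes for $\partial_t$ and $\partial_x$,
the field equations are~\cite{BR,MR}
\begin{equation}\label{einstein}
\partial_t(c^{-1}\dot\phi)=\mu^{-1}(\mu c\phi')',\qquad N'=wEN,\qquad
A'=\frac bw(1-A)-wEA,\qquad E:=\phi'^2+c^{-2}\dot\phi^2 .
\end{equation}
We require regularity at the center and the reflecting condition that $\phi$,
$A-1$, and $N-1$ be $O(\cos^dx)$ at infinity. Anti-de Sitter spacetime (AdS) is
the equilibrium $\phi=0$, $A=N=1$. Its {\bfi linear normal modes}
$e_j(x)\cos\nu_jt$ have the completely resonant frequencies $\nu_j=d+2j$,
$j\ge0$.

Bizo\'n and Rostworowski~\cite{BR} found numerically that very small solutions
of~\eqref{einstein} can collapse to black holes. Moschidis~\cite{Mos} proved
such an instability for Vlasov matter. Maliborski and Rostworowski~\cite{MR}
observed that data dominated by one mode behave differently. They constructed
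time--periodic solutions as formal series and numerically (see~\cite{FFG} for
further computations, including $d=3$). Their work raises the following
question.

\begin{problem}\label{problem}
Do the equations~\eqref{einstein} have exact time--periodic solutions that
bifurcate from the linear normal modes of AdS?
\end{problem}

To our knowledge, no such solution has been proved to exist, for any mode or
dimension. Craps, Evnin, and Vanhoof~\cite{CEV} computed the resonant cubic
interactions, and Chatzikaleas~\cite{Ch} studied the asymptotics of the
interaction coefficients. The existence theorems motivated by the problem
concern semilinear equations on a \emph{fixed} spacetime. Chatzikaleas and
Smulevici~\cite{CS} treated the conformal cubic wave equation and the
Yang--Mills equation by the method of Bambusi and Paleari~\cite{BP}. For the
cubic equation, Silimbani~\cite{Si} obtained sets of frequencies of positive
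measure, following Berti and Bolle~\cite{BB}, and Ficek and
Maliborski~\cite{FM} recently validated large solutions. Boson stars have been
constructed rigorously~\cite{CDK}, but there the field is complex, the metric
is stationary, and the equations are elliptic.

The difficulty with~\eqref{einstein} is that it is quasilinear. A solution of
mass $\eps$ changes the speed of light, and so moves $\nu_j$ by an amount of
order $\eps j$. A Diophantine condition relating its frequency to the numbers
$\nu_j$ therefore does not control the small divisors. We impose the arithmetic
condition on the rotation number of the radial light rays of the unknown
metric, and solve for the frequency. This works because, once the light rays
are straightened, the rest of the linearized gravitational interaction behaves
as an operator of order zero (Proposition~\ref{orderzero}). The use of badly
approximable numbers comes from~\cite{BP}. Changes of variables that make the
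principal part constant were used for standing water waves by Iooss, Plotnikov,
and Toland~\cite{IPT}. Newton's method with an approximate inverse is due to
Zehnder~\cite{Ze}.

We answer Problem~\ref{problem} in two theorems:
\begin{itemize}
\item Theorem~\ref{main} shows, for any $d\ge3$, that time--periodic solutions
bifurcate from every mode for which certain explicit integrals do not vanish.
\item Theorem~\ref{verify} checks this hypothesis for \emph{every} mode when
$d=3$, and for the fundamental mode when $d=4$. In these cases the existence
result is unconditional.
\end{itemize}

The material is arranged in three further sections:
\begin{itemize}
\item Section~\ref{prelim} rewrites the equations, introduces the function
spaces, and proves a selection rule.
\item Section~\ref{mainsec} states and proves the existence theorem.
\item Section~\ref{checksec} computes the integrals in its hypotheses.
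\end{itemize}

\section{Preliminaries}\label{prelim}

We fix $d\ge3$ and a mode $n\ge0$, and write $\nu=\nu_n$,
$T_\circ=2\pi/\nu$, $\T=\mathbb R/T_\circ\mathbb Z$. Integrals in $x$ without
limits are over $[0,\pi/2]$.

\subsection{The field equations as a wave--Poisson system}

Define the operators
\[
W=w\partial_x,\qquad Lu=-\mu^{-1}(\mu u')',\qquad
P_\circ u=-\mu^{-1}(\mu b^{-1}u')'=b^{-1}Lu+4b^{-2}Wu .
\]
Given $N'=wEN$, the equation for $A$ is equivalent to $N=c+b^{-1}Wc$. Since
$b+w'=d-1$, the derivative of this expression is $-wP_\circ c$. Hence, near
AdS, \eqref{einstein} is equivalent to
\begin{equation}\label{wp}
\partial_t(c^{-1}\dot\phi)-\mu^{-1}(\mu c\phi')'=0,\qquad
P_\circ c+(c+b^{-1}Wc)(\phi'^2+c^{-2}\dot\phi^2)=0,
\end{equation}
with $N=c+b^{-1}Wc$ and $A=c/N$. The conditions at the center and at infinity
hold if $\phi$ and $c-1$ are $\cos^dx$ times regular even functions of $x$.

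We recall why no Einstein equation is missing. The mass function
$m=\mu(1-A)/w$ satisfies $m'=\mu AE$, and~\eqref{einstein} gives
$(N\dot m)'=2(\mu c\phi'\dot\phi)'$. Integration from the center yields the
mixed equation $N\dot m=2\mu c\phi'\dot\phi$. The angular equation follows from
the Bianchi identity.

\subsection{Function spaces}\label{spaces}

Let $\Sigma=\T\times[-\pi/2,\pi/2]$. Let $\cC$ be the algebra of smooth
functions on $\Sigma$ that are even in $x$. Let $\cC_\circ$ consist of those
$f\in\cC$ with $f'=0$ at $x=\pm\pi/2$, that is, with $f'/w\in\cC$. Put
\[
\cX=\cos^dx\cdot\cC_\circ,\qquad \cY=\cos^dx\cdot\cC .
\]
The subspaces $\cX_\pm$, $\cY_\pm$ consist of the functions that are even in
$t$ and satisfy $u(t+T_\circ/2,x)=\pm u(t,x)$. We write $|\cdot|_r$ for the
$C^r$ norm. For a function regarded as an element of $\cX$ or $\cY$, it means
the $C^r$ norm of $u/\cos^dx$.

The operator $W$ preserves $\cC$, $\cC_\circ$, $\cX$, and $\cY$. The operator
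$L$ maps $\cX$ to $\cY$, because
\begin{equation}\label{sphere}
L(f\cos^dx)=\cos^dx\,(d^2-\Delta)f,\qquad
\Delta f=\varsigma^{-1}(\varsigma f')',\qquad
\varsigma=\sin^{d-1}x\cos^{d+1}x .
\end{equation}
Here $\Delta$ is the Laplacian on the $O(d)\times O(d+2)$--invariant functions
on $S^{2d+1}$. Thus $L$ is self--adjoint in $L^2(\mu\,dx)$, with simple
eigenvalues $\nu_j^2$. We normalize its eigenfunctions by
$\nu_j^2\int e_j^2\mu\,dx=1$.

Let $H^k$ be the Hilbert scale with norms $\|L^{k/2}u\|_{L^2(\mu\,dx)}$. We
denote by $\|\cdot\|_k$ the norm of $L^2(\T;H^k)$, with the measure
$dt/T_\circ$. For $k=0$ we write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.
Direct computation gives
\begin{equation}\label{ident}
[L,W]=2w'L+4W,\qquad (Wu)'=-wLu-bu',\qquad W^*=-W-w'-d+1 .
\end{equation}
We combine these with $\|u\|_1=\|u'\|$, with $L(au)=aLu-2a'u'+uLa$, and with
duality. For $f\in\cC$ and $a\in\cC_\circ$ we find that the maps
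\begin{equation}\label{maps}
f:H^k\to H^k\ \ (|k|\le1),\qquad a:H^k\to H^k\ \ (|k|\le2),\qquad
fW:H^k\to H^{k-1}\ \ (-1\le k\le2)
\end{equation}
are bounded in terms of $|f|_2$ and $|a|_2$. Moreover $P_\circ:H^k\to H^{k-2}$
is an isomorphism for $k=0,1,2$. This follows from the Lax--Milgram lemma for
$k=1$, from $L=bP_\circ-4b^{-1}W$ for $k=2$, and by duality for $k=0$.

To keep track of high derivatives we use an integer $S\ge1$ and a scale
$K\ge1$. We fix $s=2d+10$ and set
\[
|u|_{r,K}=|u|_r+K^{-S}|u|_{r+S},\qquad
\|u\|_*=\sum_{i+j\le s+S}K^{-(i+j-s)_+}\|\partial_t^iW^ju\| .
\]
By interpolation, $|u|_i\le CK^{(i-r)_+}|u|_{r,K}$ for $i\le r+S$. Note that
\begin{equation}\label{super}
(i-r)_++(j-r)_+\le(i+j-r)_+ .
\end{equation}
Products, smooth functions of the unknowns, and compositions with
diffeomorphisms near the identity or their inverses therefore obey the usual
estimates in the norms $|\cdot|_{r,K}$, $r\geq1$, with constants independent of
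$K$. These are the standard tame estimates~\cite{Ha}. Likewise
$\|fu\|_*\le C|f|_{s,K}\|u\|_*$.

\begin{lemma}\label{reg}
Let $u\in H^{s+S-2}(\T;H^2)$ be a possibly vector valued solution of
\[
Lu=f_1\ddot u+f_2W\dot u+f_3\dot u+f_4Wu+f_5u+g,
\]
where the $f_i$ have entries in $\cC$ and $g$ has entries in $\cY$. Then
$|u|_{7,K}\le C(\|u\|_*+|g|_{s,K})$, with $C$ depending only on $d$, $S$, and
bounds for $|f_i|_{s,K}$. Also $(u/\cos^dx)'=0$ at $x=\pm\pi/2$. If
$u\in C^\infty(\T;H^2)$, then $u\in\cX$.
\end{lemma}

\pf Regard $f=u/\cos^dx$ as a function on $\T\times S^{2d+1}$. On the sphere,
$W$ is a smooth vector field and the $f_i$ are bounded with all their time
derivatives. Let $1/p_i=1/2-i/(2d+1)$ for $0\le i\le d$. Elliptic regularity
and the embeddings $W^{2,p_i}\subset W^{1,p_{i+1}}$ bound $f$ successively in
$W^{2,p_0},\dots,W^{2,p_d}\subset C^1$. Each step costs two time derivatives,
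and the Sobolev embedding in $t$ costs one more. By~\eqref{super}, the
functions $\partial_t^if$ and $\partial_t^if'$ are continuous for $i\le7+S$ and
bounded by $CK^{(i-7)_+}(\|u\|_*+|g|_{s,K})$.

Next, $f'=\varsigma^{-1}\int_{x_\circ}^x\varsigma\,\Delta f$ for both
$x_\circ=0$ and $x_\circ=\pi/2$. Rescale the interval of integration to
$[0,1]$. This shows that the $C^{j+2}$ norm of $f$ in $x$ is bounded by
$\sup|f|$ and the $C^j$ norm of $\Delta f$. The equation then bounds
$\partial_t^i\partial_x^{j+2}f$ by derivatives of total order at most $i+j+2$,
of which at most $j+1$ are in $x$. We conclude by induction on $j$.\epf

\subsection{The resonance space and a selection rule}

For each odd $l\geq1$ there is one $j$ with $\nu_j=l\nu$. We put
$u_l=e_j\cos l\nu t\in\cX_-$. The {\bfi resonance space} $U$ is the closed span
of the $u_l$ in $L^2$. Define
\begin{equation}\label{mpm}
m^\pm_{ij}(x)=\int_0^x(e_i'e_j'\mp\nu_i\nu_je_ie_j)\,\mu\,dx
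=\mu\,\frac{\nu_ie_ie_j'\pm\nu_je_i'e_j}{\nu_i\pm\nu_j},\qquad
M_j=\tfrac12m^-_{jj},\qquad d\sigma=\frac b\mu\,dx .
\end{equation}
The second expression is valid when its denominator is not zero. The function
$M_j$ increases from $0$ to $1$. Let
$\chi_{ij}(x)=-\int_x^{\pi/2}m^+_{ij}\,d\sigma$. Part (ii) of the next lemma is
a form of the selection rule of~\cite{CEV}.

\begin{lemma}\label{select}
{\bf (i)} $\int\chi_{ij}\cos((\nu_i+\nu_j)x)\,dx=0$.

\noindent{\bf (ii)} If $\nu_r=\nu_i+\nu_j+\nu_k$, then
$\int m^+_{ij}m^-_{kr}\,d\sigma=0$.
\end{lemma}

\pf Put $\zeta=\cos x$ and $\vartheta=\zeta\partial_\zeta$. We have
$L\zeta^q=q^2\zeta^q-q(q-d)\zeta^{q-2}$. So $e_j$ is $\zeta^d$ times an even
polynomial in $\zeta$ and, up to a constant factor,
\[
e_j=\zeta^{\nu_j}\big(1-\kappa(\nu_j)\zeta^{-2}+\cdots\big),\qquad
\kappa(q)=\frac{q(q-d)}{4(q-1)} .
\]
Let $p=\nu_i+\nu_j$ and $\chi=\chi_{ij}$. By~\eqref{mpm},
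$p\,\vartheta\chi=(d-2\zeta^2)(\nu_ie_i\vartheta e_j+\nu_je_j\vartheta e_i)$.
Thus $\chi$ is an even polynomial divisible by $\zeta^{2d}$ and, up to a
constant factor,
\[
\vartheta\chi=\zeta^{p+2}\Big(1-\frac p4\zeta^{-2}+\cdots\Big),\qquad
\chi=\zeta^{p+2}\Big(\frac1{p+2}-\frac14\zeta^{-2}+\cdots\Big).
\]
The coefficient of $e^{\mathrm ipx}$ in $\chi$ is
$2^{-p-2}-\frac14\,2^{-p}=0$. This proves (i).

Now let $q=\nu_k$. Two integrations by parts turn the integral in (ii) into
$-\int Fe_r\mu\,dx$, where
\[
F=q(p+2q)\chi e_k-\chi'e_k'
=q(p+2q)\chi e_k+(1-\zeta^{-2})\,\vartheta\chi\,\vartheta e_k .
\]
This is $\zeta^d$ times an even polynomial. The expansions above give
\[
F=\frac{q\,\zeta^{\nu_r+2}}{p+2}
\Big(2(\nu_r+1)-\tfrac12(\nu_r+2)(\nu_r+2-d)\zeta^{-2}+\cdots\Big).
\]
Its two leading coefficients are proportional to those of $e_{r+1}$. Hence $F$
is a combination of $e_{r+1}$ and $e_0,\dots,e_{r-1}$, and is orthogonal to
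$e_r$.\epf

\section{The main result}\label{mainsec}

\subsection{Periodic solutions near a linear mode}

We need the following numbers, in which $l\ge3$ is odd and $\nu_j=l\nu$:
\begin{align*}
\lambda_\circ&=-\int\Big(M_n^2+\tfrac18(m^+_{nn})^2\Big)d\sigma<0,\qquad\qquad
H_\infty=-\lambda_\circ-\int\frac{2x}\pi M_n\,d\sigma,\\
H_l&=-\lambda_\circ-\int M_nM_j\,d\sigma
-\frac14\int\Big((m^+_{nj})^2+(m^-_{nj})^2\Big)d\sigma .
\end{align*}
We also set $v_\circ=e_n\cos\nu t$ and
$\psi_\circ=-\int_x^{\pi/2}M_n\,d\sigma+\frac12\chi_{nn}\cos2\nu t$.

\begin{theorem}\label{main}
Let $d\ge3$ and $n\ge0$. Assume that
\begin{enumerate}
\item[{\bf (H1)}] $H_\infty\ne0$;
\item[{\bf (H2)}] $H_l\neq0$ for every odd $l\ge3$.
\end{enumerate}
Then for each integer $k\ge5$ there is a set $\mathcal E\subset(0,1)$ with the
following properties. Its intersection with every interval $(0,\eps_\circ)$ has
Hausdorff dimension one. For each $\eps\in\mathcal E$ the
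equations~\eqref{einstein} have a solution with
\begin{equation}\label{blow}
\phi(t,x)=\sqrt\eps\,v(\omega t,x),\qquad c(t,x)=1+\eps\psi(\omega t,x),
\end{equation}
where $v/\cos^dx$ and $\psi/\cos^dx$ belong to $C^k(\Sigma)$ and are even in
$x$, and
\[
|v-v_\circ|_k+|\psi-\psi_\circ|_k=O(\eps),\qquad
\omega=1+\lambda_\circ\eps+O(\eps^2).
\]
In particular, the solution is periodic in time with minimal period
$T_\circ/\omega$.
\end{theorem}

\begin{remark}\normalfont
The mass function of the solution is
$\eps(M_n+\frac12m^+_{nn}\cos2\nu\omega t)+O(\eps^2)$. So the total mass is
$\eps+O(\eps^2)$, and the metric itself oscillates. Since $A$ is close to $1$,
there are no trapped spheres.\ \ $\blacklozenge$
\end{remark}

\begin{remark}\normalfont
Hypothesis {\bf (H2)} is a Morse condition on the quartic Hamiltonian, as
in~\cite{Or}. Hypothesis {\bf (H1)} says that the rotation number of the light
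rays varies with the mass.\ \ $\blacklozenge$
\end{remark}

\begin{remark}\normalfont
The set $\mathcal E$ that we construct has Lebesgue measure zero and depends on
$k$. We do not claim that the formal series of~\cite{MR}
converge.\ \ $\blacklozenge$
\end{remark}

\subsection{Proof of Theorem~\ref{main}}

We add the eikonal equation to the system and solve the enlarged system
formally. We then use the optical function to invert the linearized equations,
and conclude by Newton's method.

\subsubsection{The blow up and the optical function}

Let $\mathcal B$ be the space of smooth functions $\beta$ on $\Sigma$ that are
$T_\circ/2$--periodic in $t$, satisfy $\beta(-t,-x)=-\beta(t,x)$, and have the
same values of $\beta,\beta',\beta''$ at $x=\pi/2$ and $x=-\pi/2$. Define
$\mathcal R$ in the same way, but with $F(-t,-x)=F(t,x)$ and with only $F$ and
$F'$ required to match.

Our unknown is
$z=(v,\psi,\lambda,\beta)\in\cX_-\times\cX_+\times\mathbb R\times\mathcal B$.
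Given $\eps$ and a number $\Omega=1+O(\eps)$, we put
\[
c=1+\eps\psi,\qquad\omega=1+\eps\lambda,\qquad\theta=t+\Omega x+\eps\beta,\qquad
\Box v=\omega^2\partial_t(c^{-1}\dot v)-\mu^{-1}(\mu cv')' .
\]
We define $\cF(z)\in\cY_-\times\cY_+\times\mathcal R$ by
\[
\cF_1=\eps^{-1}\Box v,\qquad
\cF_2=P_\circ\psi+(c+b^{-1}Wc)(v'^2+\omega^2c^{-2}\dot v^2),\qquad
\cF_3=\eps^{-1}\Big(\frac{\theta'}{\dot\theta}-\frac\omega c\Big).
\]
Under~\eqref{blow}, the equations $\cF_1=\cF_2=0$ are~\eqref{wp}. The equation
$\cF_3=0$ says that the level curves of $\theta$ are radial light rays. In that
case the field makes on average $\nu\Omega/2$ oscillations while a ray crosses
the spacetime.

Let $D_\circ=\partial_t^2+L$. Apart from the linear term $\eps^{-1}D_\circ v$
in $\cF_1$, the map $\cF$ is smooth in $\eps$ at $\eps=0$. It loses two
derivatives.

\subsubsection{The critical point and the formal solution}

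Write $E(u,v)=\dot u\dot v+u'v'$. Integration by parts gives
\begin{equation}\label{green}
\int(P_\circ^{-1}f)\,g\,\mu\,dx
=\int\Big(\int_0^xf\mu\Big)\Big(\int_0^xg\mu\Big)d\sigma .
\end{equation}
Also,
\begin{equation}\label{flux}
\int_0^xE(e_i\cos\nu_it,\,e_j\cos\nu_jt)\,\mu
=\tfrac12m^+_{ij}\cos(\nu_i+\nu_j)t+\tfrac12m^-_{ij}\cos(\nu_i-\nu_j)t .
\end{equation}
In particular $\psi_\circ=-P_\circ^{-1}E(v_\circ,v_\circ)\in\cX_+$. At
$(\psi_\circ,\lambda_\circ)$ we have $\Box=D_\circ+\eps Q+O(\eps^2)$, where
\[
\langle Qh,u\rangle=-2\lambda_\circ\langle\dot h,\dot u\rangle
+\langle\psi_\circ,E(h,u)\rangle .
\]
Define
$\cH(h,u)=\langle Qh,u\rangle-2\langle P_\circ^{-1}E(v_\circ,h),E(v_\circ,u)\rangle$.

\begin{lemma}\label{hess}
The function $Qv_\circ$ is orthogonal to $U$. The matrix $\cH(u_l,u_{l'})$ is
diagonal, with entries $2\lambda_\circ$ for $l=1$ and $H_l$ for $l\ge3$.
\end{lemma}

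\pf Let $l<l'$ correspond to the modes $j,j'$. By~\eqref{green}
and~\eqref{flux}, the quantities $\langle\psi_\circ,E(u_l,u_{l'})\rangle$ and
$\langle P_\circ^{-1}E(v_\circ,u_l),E(v_\circ,u_{l'})\rangle$ vanish upon
averaging in time, unless $l'=l+2$. In that case they are multiples of
$\int m^+_{nn}m^-_{jj'}d\sigma$ and $\int m^+_{nj}m^-_{nj'}d\sigma$, which are
zero by Lemma~\ref{select}. The diagonal entries, and the equality
$\langle Qv_\circ,v_\circ\rangle=0$, follow from the same formulas and
$\|\dot u_l\|^2=\frac12$.\epf

Thus $v_\circ$ is a critical point of the quartic function
$-\langle P_\circ^{-1}E(v,v),E(v,v)\rangle$ on the level set
$\|\dot v\|^2=\frac12$ of $U$, with Lagrange multiplier $4\lambda_\circ$. By
{\bf (H2)} its Hessian has no kernel.

\begin{lemma}\label{formal}
For every integer $R\ge1$ there are polynomials in $\eps$,
\[
z_\eps=(v_\circ+\eps v_1+\cdots,\ \psi_\circ+\eps\psi_1+\cdots,\ \lambda_\circ,\
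\beta_0+\eps\beta_1+\cdots),\qquad \Omega=1-H_\infty\eps+\cdots,
\]
such that $|\cF(z_\eps)|_r=O(\eps^{R+1})$ for every $r$.
\end{lemma}

\pf We construct formal series and truncate them. All the $v_i$ and $\psi_i$
will be trigonometric polynomials in $t$. For such a polynomial $g\in\cY_-$,
the equation $D_\circ h=g$ is solvable in $\cX_-$ exactly when $g\perp U$, by
Lemma~\ref{reg}.

At order zero, $\cF_1=0$ reads $D_\circ v_1+Qv_\circ=0$. By Lemma~\ref{hess}
this determines $v_1$ modulo $U$. At order $i\ge1$, the equation $\cF_2=0$ gives
$\psi_i=-2P_\circ^{-1}E(v_\circ,v_i)$ plus known terms. The equation $\cF_1=0$
then prescribes $D_\circ v_{i+1}$. Its solvability conditions prescribe
$\cH(v_i,u_l)$ for all $l$, and only finitely many of them are non trivial. By
Lemma~\ref{hess} they determine the component of $v_i$ in $U$.

For $\cF_3=0$, write $\omega/c=1+\eps\varpi$ and
$\Omega=1+\eps\widetilde\Omega$, with
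$\widetilde\Omega=\sum_{i\ge0}\Omega_i\eps^i$. The equation becomes
\[
\beta'-\dot\beta=\varpi-\widetilde\Omega+\eps\varpi\dot\beta,\qquad
\varpi=\lambda_\circ-\psi_\circ+O(\eps).
\]
For $F\in\mathcal R$, the equation $\beta'-\dot\beta=F$ is solvable in
$\mathcal B$ when the ray average
$\frac1\pi\int_{-\pi/2}^{\pi/2}F(t-x,x)\,dx$ vanishes for all $t$. A solution is
$\int_0^xF(t+x-y,y)\,dy$. To it we may add $\xi(t+x)$, for any smooth odd
$T_\circ/2$--periodic $\xi$.

By Lemma~\ref{select}(i), the ray average of $\lambda_\circ-\psi_\circ$ is the
constant $-H_\infty$. So order zero is solvable with $\Omega_0=-H_\infty$. Let
$\xi_i$ be the free function in $\beta_i$. The solvability condition at order
$i+1$ equates $H_\infty\dot\xi_i+\Omega_{i+1}$ to a known even function of $t$.
By {\bf (H1)} this determines $\Omega_{i+1}$ and $\xi_i$.\epf

From now on $\Omega$ is this polynomial, and $\alpha=\nu(\Omega-1)$. By
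{\bf (H1)}, $|\alpha|$ is comparable to $\eps$. Fix $\gamma\in(0,1)$. We call
$\eps$ {\bfi admissible} if $\operatorname{dist}(p/\alpha,\mathbb Z)\ge\gamma/p$
for all integers $p\ge1$. For such $\eps$,
\begin{equation}\label{dio}
|l\alpha-p|\ge\frac\gamma{2l}\qquad\text{for all integers } l\ge1,\ p\ne0 .
\end{equation}
Indeed, if the left side is at most $\frac12$, then $|p|\le2l|\alpha|$, while
$|l\alpha-p|\ge\gamma|\alpha|/|p|$.

Set $r_\circ=s+10$. Until the end of Section~\ref{inversion} we assume that
$\eps$ is admissible and small, and that $z$ is smooth with
\begin{equation}\label{near}
|z-z_\eps|_{r_\circ,K}\le\eps .
\end{equation}
Constants and smallness thresholds may depend on $d,n,R,S,\gamma$. They do not
depend on $\eps$, $K$, or $z$.

\subsubsection{Straightening the light rays}

We use three types of operators, with coefficients $a_i\in\cC_\circ$ and
$f_i\in\cC$:
\begin{gather*}
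\text{I:}\quad a_1\partial_t+f_1W+f_2,\qquad\qquad
\text{II:}\quad a_1L+f_1W+f_2,\\
\text{III:}\quad a_1\partial_t^2+a_2L+f_1W\partial_t+f_2\partial_t+f_3W+f_4 .
\end{gather*}
By~\eqref{ident}, each type is stable under commutators with $\partial_t$ and
$W$.

Let $p_\pm(t,x)=(\theta'/\dot\theta)(t,\pm x)=\omega/c+\eps\cF_3(t,\pm x)$. Let
$\tBox$ be the symmetric operator with quadratic form
\[
\langle\tBox h,h\rangle=\frac1{T_\circ}\int_\T\int\frac{2\omega}{p_++p_-}
(h'+p_-\dot h)(h'-p_+\dot h)\,\mu\,dx\,dt .
\]
The matching conditions on $\beta$ imply that $p_++p_-$ and $p_+p_-$ lie in
$\cC_\circ$, and that $p_+-p_-\in w\,\cC$. So $\tBox$ is of type III, with
$a_1,a_2=1+O(\eps)$. It equals $\Box$ when $\cF_3=0$, and in general
\begin{equation}\label{defect}
|\eps^{-1}(\Box-\tBox)h|_0\le C|\cF_3(z)|_2\,|h|_2 .
\end{equation}

Define coordinates $(\tau,y)$ by $\tau\pm\Omega y=\theta(t,\pm x)$. They give a
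diffeomorphism of $\Sigma$ that is $O(\eps)$--close to the identity in
$|\cdot|_{r_\circ,K}$. It commutes with both reflections and with the shift by
$T_\circ/2$. At $x=\pm\pi/2$ we have $y=x$, $\tau'=0$, and $y''=0$.
Consequently it preserves $\cC$ and $\cC_\circ$, and the functions
$\sin y/\sin x$ and $\cos y/\cos x$ belong to $\cC_\circ$. Put
\[
\varrho=\Big(\frac{\tan x}{\tan y}\Big)^{\frac{d-1}2},\qquad
J=\frac\omega\Omega\det\frac{\partial(\tau,y)}{\partial(t,x)},\qquad
\Phi h=\varrho^{-1}h(\tau,y),\qquad D=\Omega^2\partial_t^2+L .
\]

\begin{lemma}\label{straight}
The maps $\Phi^{\pm1}$ preserve $\cX_-$ and $\cY_-$, and are uniformly bounded
for $\|\cdot\|$ and $\|\cdot\|_*$. Moreover
$\tBox\,\Phi=J\,\Phi\,(D+\eps f_\circ)$, where $f_\circ\in\cC$ and
$|f_\circ|_{s,K}\le C$.
\end{lemma}

\pf The fields $\partial_\tau$ and $w(y)\partial_y$ are combinations of
$\partial_t$ and $W$, and conversely, with coefficients in $\cC$ bounded in
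$|\cdot|_{s,K}$. With the preceding remarks this gives the first claim.

Write $\theta_\pm=\theta(t,\pm x)$. The field $\partial_x\pm p_\mp\partial_t$
annihilates $\theta_\mp$. Hence
\[
\partial_y\pm\Omega\partial_\tau
=\frac{2\Omega\,(\partial_x\pm p_\mp\partial_t)}{(p_++p_-)\dot\theta_\pm},\qquad
\det\frac{\partial(\tau,y)}{\partial(t,x)}
=\frac{(p_++p_-)\dot\theta_+\dot\theta_-}{2\Omega}.
\]
It follows that
\[
\langle\tBox h,h\rangle=\frac{\omega}{\Omega T_\circ}\int_\T\int
(h_y^2-\Omega^2h_\tau^2)\,\varrho^2\mu(y)\,dy\,d\tau .
\]
Taking $\varrho h$ as the unknown gives the stated formula, with
$\eps f_\circ=-\varrho^{-1}D\varrho$ computed in the coordinates $(\tau,y)$.
Since $\varrho\in\cC_\circ$ and $\varrho=1+O(\eps)$, this function lies in $\cC$
and is $O(\eps)$.\epf

\subsubsection{The gravitational interaction has order zero}

Consider the partial derivatives $B_1=\partial_\psi\cF_1$,
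$B_2=\partial_v\cF_2$, and $P=\partial_\psi\cF_2$. We have
\[
B_1q=-\omega^2\partial_t(c^{-2}\dot vq)-v'q'+qLv,\qquad
B_2h=2(c+b^{-1}Wc)(v'h'+\omega^2c^{-2}\dot v\dot h).
\]
Both are of type I. The operator $P=P_\circ+\eps(f_1W+f_2)$ is of type II.
By~\eqref{maps}, $P:H^k\to H^{k-2}$ is uniformly invertible for $k=0,1,2$ at
each time. By Lemma~\ref{reg}, $P^{-1}\cY\subset\cX$. The coefficients of $B_1$,
$B_2$, $P$, and $\tBox$ are bounded in $|\cdot|_{s+3,K}$, by~\eqref{near}.

\begin{proposition}\label{orderzero}
Let $h\in\cX$, $g\in\cY$, and $q=P^{-1}(g-B_2h)$. Then
\[
\|q\|_*+\|B_1q\|_*\le C\big(\|h\|_*+\|\tBox h\|_*+|g|_{s+1,K}\big).
\]
If $g=0$, then also $\|B_1q\|\le C(\|h\|+\|\tBox h\|)$.
\end{proposition}

\pf Put
\[
\mathsf a(h)=\|h\|+\|\dot h\|_{-1}+\|\ddot h\|_{-2},\qquad
\mathsf b(g)=\|g\|_{-1}+\|\dot g\|_{-2},\qquad
\mathsf c(q)=\|q\|_1+\|\dot q\| .
\]
Let $O_1,O_2,O_3$ be operators of types I, II, III. By~\eqref{maps},
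\begin{equation}\label{upper}
\mathsf b(O_1h)+\|O_3h\|_{-2}\le C\mathsf a(h),\qquad
\|O_1q\|+\mathsf b(O_2q)\le C\mathsf c(q),
\end{equation}
with constants linear in the $C^3$ norms of the coefficients. We claim the
reverse bounds
\begin{equation}\label{lower}
\mathsf a(h)\le C\big(\|h\|+\|\tBox h\|_{-2}\big),\qquad
\mathsf c(q)\le C\mathsf b(Pq).
\end{equation}
For the first, we solve for $\ddot h$ in $\tBox h$ and get
$\|\ddot h\|_{-2}\le C(\|\tBox h\|_{-2}+\|h\|+\|\dot h\|_{-1})$. The last term
can be absorbed, because periodicity gives
$\|\dot h\|_{-1}^2\le\|h\|\,\|\ddot h\|_{-2}$. The second bound follows from the
invertibility of $P$ and the identity $P\dot q=\partial_t(Pq)-\dot Pq$.
Together, \eqref{upper} and~\eqref{lower} prove the last assertion.

For a multi--index $\iota=(i,j)$ with $|\iota|\le s+S$, let
$Z^\iota=\partial_t^iW^j$. If $O$ is one of $B_1,B_2,P,\tBox$, then
\[
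Z^\iota O=OZ^\iota+\sum_{\iota'<\iota}O_{\iota'}Z^{\iota'} .
\]
Here $O_{\iota'}$ has the same type as $O$, and its coefficients have $C^3$ norm
at most $CK^{(|\iota|-|\iota'|-s)_+}$. Apply~\eqref{lower} to $Z^\iota h$ and
bound the commutators by~\eqref{upper}. Induction on $|\iota|$
and~\eqref{super} give
\[
\mathsf a(Z^\iota h)\le CK^{(|\iota|-s)_+}\big(\|h\|_*+\|\tBox h\|_*\big).
\]
By~\eqref{upper} the same bound holds for $\mathsf b(Z^\iota B_2h)$. A second
induction, applied to $Pq=g-B_2h$, gives it for $\mathsf c(Z^\iota q)$, with
$|g|_{s+1,K}$ added in the bracket. One more use of~\eqref{upper} bounds
$\|Z^\iota B_1q\|$.\epf

\subsubsection{Inversion of the linearized equations}\label{inversion}

We first keep the frequency and the optical function fixed.

\begin{proposition}\label{fixed}
For $(g_1,g_2)\in\cY_-\times\cY_+$, the system
\begin{equation}\label{lin}
\eps^{-1}\tBox h+B_1q=g_1,\qquad B_2h+Pq=g_2
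\end{equation}
has a solution with $|(h,q)|_{7,K}\le C|(g_1,g_2)|_{s+1,K}$. It satisfies the
symmetry and boundary conditions of $\cX_-\times\cX_+$.
\end{proposition}

\pf \emph{Step 1: the small divisors.} On $e_j\cos l\nu t$, with $l\geq1$ odd,
the operator $D$ has the eigenvalue
\[
(p-l\alpha)(\nu_j+l\nu\Omega),\qquad p=\nu_j-l\nu\in\mathbb Z .
\]
If $p\ne0$, its modulus is at least $\gamma/2$, by~\eqref{dio}. If $p=0$, it is
at least $\eps l^2/C$. Hence $\Gamma=\eps D^{-1}$ satisfies
\begin{equation}\label{gamma}
\|\Gamma|_{U^\perp}\|\le C\eps,\qquad\|\Gamma u_l\|\le Cl^{-2}\|u_l\| .
\end{equation}
By Lemma~\ref{reg}, $\Gamma$ maps $\cY_-$ to $\cX_-$.

We eliminate $q$ from~\eqref{lin} and put $h=\Phi\Gamma\varphi$. By
Lemma~\ref{straight} the system becomes $(I+\cV\Gamma)\varphi=\hat g$, where
\[
\cV=f_\circ-\Phi^{-1}J^{-1}B_1P^{-1}B_2\Phi,\qquad
\hat g=\Phi^{-1}J^{-1}(g_1-B_1P^{-1}g_2).
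\]
Proposition~\ref{orderzero} gives $\|\hat g\|_*\le C|(g_1,g_2)|_{s+1,K}$ and,
for $u\in\cX_-$,
\begin{equation}\label{rel}
\|\cV u\|\le C(\|u\|+\|Du\|),\qquad\|\cV u\|_*\le C(\|u\|_*+\|Du\|_*).
\end{equation}

\emph{Step 2: the estimate in $L^2$.} We claim that, for small admissible
$\eps$,
\begin{equation}\label{l2}
\|\varphi\|\le C\|(I+\cV\Gamma)\varphi\|,\qquad\varphi\in\cY_- .
\end{equation}
Otherwise there are sequences $\eps\to0$, $z$, and $\varphi$ with
$\|\varphi\|=1$ and $\|(I+\cV\Gamma)\varphi\|\to0$. By~\eqref{gamma}, a
subsequence of $\Gamma\varphi$ converges in $L^2$ to some $h_\circ\in U$.
By~\eqref{rel}, $1\le o(1)+C(\|\Gamma\varphi\|+\eps)$, so $h_\circ\ne0$. Since
$\Phi\to I$ strongly, $h=\Phi\Gamma\varphi$ also tends to $h_\circ$. Moreover
\[
\eps^{-1}\tBox h-B_1P^{-1}B_2h\to0\quad\text{in }L^2 .
\]
Pair this with a fixed $u_l$ and move the operators onto $u_l$. We have
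$D_\circ u_l=0$, and $\cF_3(z)\to0$ in $C^2$ by~\eqref{near}. Hence
$\eps^{-1}\tBox u_l\to Qu_l$ in $L^2$. Also
$(P^*)^{-1}B_1^*u_l\to P_\circ^{-1}E(v_\circ,u_l)$ in $H^1(\T;H^2)$, and the
coefficients of $B_2$ tend to those of $2E(v_\circ,\cdot)$. In the limit we get
$\cH(h_\circ,u_l)=0$, where $\cH(\cdot,u_l)$ is extended to $L^2$ by
continuity. Lemma~\ref{hess} and {\bf (H2)} force $h_\circ=0$, a contradiction.

\emph{Step 3: higher derivatives.} For $u\in\cX$ we have
\[
\|Wu\|^2\le\langle Lu,u\rangle=\Omega^2\|\dot u\|^2+\langle Du,u\rangle,\qquad
W^2u=w^2(\Omega^2\ddot u-Du)-bWu .
\]
Induction on the number of factors $W$ gives
\begin{equation}\label{time}
\|u\|_*\le C\sum_{i\le s+S}K^{-(i-s)_+}\|\partial_t^iu\|+C\|Du\|_* .
\end{equation}
Let $\Pi_\ell$ be the orthogonal projection onto the span of the $u_l$ with
$l\le\ell$. From~\eqref{gamma}, \eqref{rel}, and~\eqref{time} we obtain
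\[
\|\cV\Gamma(I-\Pi_\ell)\varphi\|_*\le(C\ell^{-2}+C_\ell\,\eps)\|\varphi\|_*,\qquad
\|\cV\Gamma\Pi_\ell\varphi\|_*\le C_\ell\|\varphi\| .
\]
Choose $\ell$ large, and then $\eps$ small, so that the bracket is at most
$\frac12$. On the completion of $\cY_-$ for $\|\cdot\|_*$, the operator
$I+\cV\Gamma$ is then the sum of an invertible operator and one of finite rank.
So it is Fredholm of index zero. By~\eqref{l2} it satisfies
$\|\varphi\|_*\le C\|(I+\cV\Gamma)\varphi\|_*$. It is therefore invertible, with
a uniform bound.

\emph{Step 4: regularity.} Approximate $(I+\cV\Gamma)^{-1}\hat g$ in
$\|\cdot\|_*$ by $\varphi_i\in\cY_-$. Put $h_i=\Phi\Gamma\varphi_i$ and
$q_i=P^{-1}(g_2-B_2h_i)$. By~\eqref{time} and Proposition~\ref{orderzero}, these
converge in $\|\cdot\|_*$ to a pair $(h,q)$ of norm at most
$C|(g_1,g_2)|_{s+1,K}$.

Multiply the first equation of~\eqref{lin} by $\eps$, and solve the two
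equations for $Lh$ and $Lq$. This puts the system in the form of
Lemma~\ref{reg}, with uniformly bounded coefficients. The pairs $(h_i,q_i)$
solve it up to errors that tend to zero in $\|\cdot\|_*$. So they converge in
$H^{s+S-2}(\T;H^2)$, and the limit solves~\eqref{lin}. Lemma~\ref{reg} gives the
required bound.\epf

We now let the frequency vary, so as to keep the rotation number fixed.

\begin{proposition}\label{full}
For $g\in\cY_-\times\cY_+\times\mathcal R$ there is $\zeta=(h,q,\eta,\xi)$,
satisfying the symmetry and boundary conditions imposed on $z$, such that
\[
|\zeta|_{4,K}\le C\eps^{-1}|g|_{r_\circ,K},\qquad
|d\cF(z)\zeta-g|_0\le C|\cF(z)|_2\,|\zeta|_2 .
\]
\end{proposition}

\pf By~\eqref{defect} it suffices to solve $d\cF(z)\zeta=g$ with $\Box h$
replaced by $\tBox h$. The equations are
\begin{gather}
\eps^{-1}\tBox h+B_1q+\eta\,\partial_\lambda\cF_1=g_1,\qquad
B_2h+Pq+\eta\,\partial_\lambda\cF_2=g_2,\label{first}\\
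\xi'-p_+\dot\xi=\dot\theta F,\qquad F:=g_3+\eta/c-\omega q/c^2 .\label{coh}
\end{gather}
In the coordinates $(\tilde t,x)$ with $\tilde t=t+\eps\beta$, the operator
in~\eqref{coh} is $\partial_x-\Omega\partial_{\tilde t}$. We expand in the
functions $e^{\mathrm il\nu\tilde t}$, $l$ even, and solve the resulting
ordinary differential equations with equal values at $x=\pm\pi/2$.

For $l\ne0$ the divisor is $e^{\mathrm i\pi l\alpha}-1$. By~\eqref{dio} its
modulus is at least $\eps/(C|l|)$. For $l=0$ we normalize the solution to vanish
at $x=0$, and we need
\begin{equation}\label{mean}
\int_\Sigma\dot\theta^2F\,dt\,dx=0 .
\end{equation}
When this holds, we obtain $\xi$ with $|\xi|_{4,K}\le C\eps^{-1}|F|_{7,K}$. Its
symmetry follows from uniqueness. The matching of $\xi'$ and $\xi''$ follows
from~\eqref{coh}.

It remains to solve~\eqref{first} together with~\eqref{mean}. Insert
$(v_\circ+3\eps v_1,\,2\psi_\circ,\,2\lambda_\circ)$ in the left sides
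of~\eqref{first}. Up to terms that are $O(\eps)$ in $|\cdot|_{s+1,K}$, we get
\[
3(D_\circ v_1+Qv_\circ)=0,\qquad 2\big(E(v_\circ,v_\circ)+P_\circ\psi_\circ\big)=0 .
\]
Proposition~\ref{fixed} removes the error. So the homogeneous
system~\eqref{first} has a solution $(h^\sharp,q^\sharp,2\lambda_\circ)$ that is
bounded in $|\cdot|_{7,K}$ and has $q^\sharp=2\psi_\circ+O(\eps)$. Its
contribution to the integral in~\eqref{mean} is
\[
2\int_\Sigma(\lambda_\circ-\psi_\circ)\,dt\,dx+O(\eps)
=-2\pi T_\circ H_\infty+O(\eps).
\]
By {\bf (H1)} this is bounded away from zero. We solve~\eqref{first} with
$\eta=0$ by Proposition~\ref{fixed}, and add the multiple of the homogeneous
solution for which~\eqref{mean} holds.\epf

\subsubsection{The Newton iteration}

Take the usual smoothing operators on $\Sigma$ (see~\cite{Ha}), acting on
$v/\cos^dx$, $\psi/\cos^dx$, and $\beta$. Compose them with a projection that
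restores the boundary and symmetry conditions. Such a projection subtracts the
offending boundary values times fixed functions of $x$, and then symmetrizes. It
loses at most two derivatives. We obtain operators $\mathcal S_K$ with smooth
values such that, for $\zeta$ satisfying those conditions,
\[
|\mathcal S_K\zeta|_r\le C_rK^{r+2}|\zeta|_0,\qquad
|\mathcal S_K\zeta|_2\le C|\zeta|_4,\qquad
|\zeta-\mathcal S_K\zeta|_2\le CK^{-S}|\zeta|_{S+4}.
\]
Choose
\[
R=4r_\circ+2k+9,\qquad S=2R,\qquad S'=(R+1)(r_\circ+S),\qquad
K_i=\eps^{-(3/2)^i}.
\]
Starting from $z_0=z_\eps$, we construct smooth $z_i$ with
\begin{equation}\label{ind}
|\cF(z_i)|_0\le K_i^{-R},\qquad
|z_j-z_{j-1}|_r\le K_j^{\,r-r_\circ-k-2}\quad(1\le j\le i,\ \ 0\le r\le S'+2).
\end{equation}
For $i=0$ this follows from Lemma~\ref{formal}.

Assume~\eqref{ind} and write $K=K_i\ge\eps^{-1}$. Summing over $j$ shows that
$z_i$ satisfies~\eqref{near} and that $|z_i|_{S'+2}\le CK^{S'}$. Hence
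$|\cF(z_i)|_{S'}\le CK^{S'+1}$. By interpolation,
$|\cF(z_i)|_r\le CK^{r+1-R}$ for $r\le r_\circ+S$. Proposition~\ref{full} with
$g=-\cF(z_i)$ gives $\zeta$ with $|\zeta|_{4,K}\le CK^{r_\circ+2-R}$.

Set $z_{i+1}=z_i+\mathcal S_{K_{i+1}}\zeta$. Since
$\frac23(R-r_\circ-2)>r_\circ+k+4$, the second bound in~\eqref{ind} holds for
$j=i+1$ when $\eps$ is small.

The new error has three parts: the Taylor remainder, the defect in
Proposition~\ref{full}, and the smoothing error. The singular term
$\eps^{-1}D_\circ v$ is linear, so it does not enter the Taylor remainder. We
get
\[
|\cF(z_{i+1})|_0\le CK^{2(r_\circ+2-R)}+C\eps^{-1}K^{-S/2}K^{r_\circ+2-R}
\le K^{-3R/2}
\]
for small $\eps$, because $R>4r_\circ+8$. The smallness required of $\eps$ does
not depend on $i$. This closes the induction.

By~\eqref{ind}, the $z_i$ converge in $|\cdot|_k$ to some $z$ with $\cF(z)=0$
and $|z-z_\eps|_k\le\eps$. This is the solution in the statement.

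Let $\mathcal E$ be the union, over $\gamma$, of the sets of sufficiently small
admissible $\eps$. Admissibility depends only on $1/\alpha$ modulo one, and
$\eps\mapsto\alpha$ is a local diffeomorphism at zero. So for every $\gamma$
and $\eps_\circ$, the set $\mathcal E\cap(0,\eps_\circ)$ contains a
diffeomorphic image of
\[
\{y\in[0,1]:\operatorname{dist}(py,\mathbb Z)\ge\gamma/p\ \text{ for all }p\ge1\}.
\]
By Jarn\'\i k's theorem~\cite{Ja}, the Hausdorff dimension of this set tends to
one as $\gamma\to0$. This proves Theorem~\ref{main}.\epf

\section{The normal modes in dimensions $3+1$ and $4+1$}\label{checksec}

\begin{theorem}\label{verify}
Hypotheses {\bf (H1)} and {\bf (H2)} hold for $d=3$ and every $n\ge0$, and for
$d=4$ and $n=0$. In these cases, therefore, the Einstein
equations~\eqref{einstein} have the time--periodic solutions described in
Theorem~\ref{main}.
\end{theorem}

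\subsection{Proof for $d=3$}

Here $d\sigma=(\csc^2x+\cos2x)\,dx$. For positive integers $p,q$ of the same
parity, Fej\'er's integral gives
\begin{equation}\label{fejer}
\int\sin2px\,\sin2qx\,d\sigma=\pi\min(p,q).
\end{equation}
We need one more integral. The numbers $I_p=\int x\sin2px\,\csc^2x\,dx$ satisfy
$I_0=0$, $I_1=\pi\log2$, and $I_{p+1}-2I_p+I_{p-1}=(-1)^p\pi/p$. Hence
$I_p=\pi\int_0^1(1-(-y)^p)(1+y)^{-2}dy$. Adding the contribution of $\cos2x$, we
find for $p\ge1$
\begin{equation}\label{xint}
\int x\sin4px\,d\sigma=\frac\pi2(1+\delta_p),\qquad
\delta_p=\int_0^1y^{2p-2}\,\frac{(1-y)^2(y^2+4y+1)}{4(1+y)^2}\,dy>0 .
\end{equation}
We have $\delta_1=4\log2-\frac83$ and, summing the geometric series,
$\sum_p\delta_p=\frac18$. So $\Delta_a:=\delta_1+\dots+\delta_a$ lies in
$(0,\frac18)$.

Write $\nu=2a+1$, with $a=n+1$. The normalized eigenfunction is
\[
e_n=\frac{\nu\cot x\,\sin\nu x-\cos\nu x}{\nu\sqrt{\pi a(a+1)}} .
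\]
Substitution in~\eqref{mpm} gives
\begin{gather*}
M_n=\frac2\pi(x-F_a),\qquad
F_a=\frac{\cos2x-\cos2\nu x}{4a(a+1)\sin2x}=\frac1{2a(a+1)}\sum_{p=1}^a\sin4px,\\
m^+_{nn}=\frac1{\pi a(a+1)}\Big(\frac{2a^2}{2a+1}\sin(4a+2)x
-2\sum_{p=1}^a\sin(4p-2)x\Big).
\end{gather*}
From~\eqref{fejer} and~\eqref{xint} we obtain, for $a'\ge a$,
\[
\int(x-F_a)F_{a'}\,d\sigma=\frac\pi{12}\,\frac{a-1+3\Delta_{a'}}{a'(a'+1)},\qquad
\int(m^+_{nn})^2d\sigma=\frac{4(a^2+a+1)}{3\pi a(a+1)(2a+1)} .
\]
Therefore, with $\nu_j=l\nu=2a'+1$,
\begin{align}
H_\infty&=\frac1{3\pi a(a+1)}\Big(\frac{a^2+a+1}{2(2a+1)}-a+1-3\Delta_a\Big),
\label{Hinf}\\
H_l&=H_\infty+\frac{a-1+3\Delta_{a'}}{3\pi a'(a'+1)}
-\frac14\int\Big((m^+_{nj})^2+(m^-_{nj})^2\Big)d\sigma .\label{Hl}
\end{align}

\emph{The excited modes.} Let $a\ge2$. Since $l\ge3$, we have
$a'(a'+1)\ge9a(a+1)$. Also $\frac{a^2+a+1}{2(2a+1)}\le\frac a4+\frac15$. We drop
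the last term in~\eqref{Hl}, which is not positive. Then both
$3\pi a(a+1)H_\infty$ and $3\pi a(a+1)H_l$ are at most
\[
\frac a4+\frac15-a+1+\frac a9=\frac65-\frac{23a}{36}<0 .
\]

\emph{The fundamental mode.} Let $a=1$. By~\eqref{Hinf},
$\pi H_\infty=\frac{17}{12}-2\log2$, which lies between $0.030$ and $0.031$. In
this case $H_l$ changes sign with $l$, so we need the last term of~\eqref{Hl}
exactly. With $q=\pm\nu_j$, formula~\eqref{mpm} gives
\[
(m^\pm_{0j})^2=\frac{8\,\big((q-1)\sin(q+3)x-(q+3)\sin(q-1)x\big)^2}
{\pi^2(q^2-1)(q+3)^2}.
\]
By~\eqref{fejer}, its integral against $d\sigma$ is $16/(\pi(q+1)(q+3))$. Thus
\[
\pi H_l=\Big(\pi H_\infty+\frac{4\Delta_{a'}}{\nu_j^2-1}\Big)
-\Big(\frac4{(\nu_j+1)(\nu_j+3)}+\frac4{(\nu_j-1)(\nu_j-3)}\Big),\qquad\nu_j=3l .
\]
The two brackets compare as follows:
\begin{center}
\begin{tabular}{c|ccc}
 & $l=3$ & $l=5$ & $l\ge7$\\ \hline
first bracket & $<0.038$ & $<0.034$ & $>0.030$\\
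second bracket & $>0.116$ & $>0.037$ & $<0.019$
\end{tabular}
\end{center}
Hence $H_l\ne0$ for every odd $l\ge3$.\epf

\subsection{Proof for $d=4$}

Let $n=0$ and $y=\sin^2x$. Then $d\sigma=(y^{-2}-1)\,dy$, $M_0=3y^2-2y^3$, and
$m^+_{00}=-6y^2(1-y)^2$. This gives
$-\lambda_\circ=\frac37+\frac1{28}=\frac{13}{28}$. We show that
$\int M_0M\,d\sigma>\frac{13}{28}$ when $M=2x/\pi$, and when $M=M_j$ with
$\nu_j\ge12$. It follows that $H_\infty$ and all the $H_l$ are negative.

Put $X=\nu_j\sqrt\mu\,e_j$ and $Y=\sqrt\mu\,e_j'$. The function
$(\mu e_j')(\frac\pi2-x)$ solves $Lu=\nu_j^2u$ and is bounded at $x=0$. So it is
a multiple of $e_j$, and $Y(\frac\pi2-x)=\pm X(x)$. Hence the probability
measure $dM_j=\frac12(X^2+Y^2)\,dx$ is symmetric about $\pi/4$.

The functions $\rho_0=X^2+Y^2$, $\rho_1=X^2-Y^2$, and $\rho_2=2XY$ satisfy
\[
\rho_0'=\frac{6\rho_1}{\sin2x},\qquad
\rho_1'=\frac{6\rho_0}{\sin2x}+2\nu_j\rho_2,\qquad\rho_2'=-2\nu_j\rho_1 .
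\]
We integrate these against $\sin4x$, $\sin2x$, and $\cos2x$, respectively. The
result is $\int\cos4x\,dM_j=-9/(\nu_j^2-1)$. So $\int\cos^22x\,dM\ge\frac25$ in
all the cases considered.

Finally, $\int M_0M\,d\sigma=\int\Psi\,dM$, where
\[
\Psi=\int_x^{\pi/2}M_0\,d\sigma=\tfrac32-3y+y^2+y^3-\tfrac12y^4 .
\]
The part of $\Psi$ that is symmetric about $\pi/4$ is
$\frac{11}{32}+\frac7{16}\cos^22x-\frac1{32}\cos^42x$. Therefore
\[
\int M_0M\,d\sigma\ge\frac{11}{32}+\frac{13}{32}\cdot\frac25>\frac12>\frac{13}{28},
\]
which completes the proof of Theorem~\ref{verify}.\epf

\begin{remark}\normalfont
We can compare our frequencies with the formal computations in the literature.
Those use the proper time at the center and the squared amplitude
$\epsilon^2=\eps/\nu^2$. In these terms our frequency is
$\nu+\nu^3\big(\lambda_\circ+\int M_n\,d\sigma\big)\epsilon^2+O(\epsilon^4)$. For
$n=0$ the coefficient of $\epsilon^2$ is
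$27\big(\frac8{3\pi}-\frac5{4\pi}\big)=\frac{153}{4\pi}$ when $d=3$, and
$64\big(\frac32-\frac{13}{28}\big)=\frac{464}7$ when $d=4$. These are the values
found in~\cite{BR} and~\cite{MR}.\ \ $\blacklozenge$
\end{remark}

\medskip

\noindent\textbf{Conclusions.} Every spherically symmetric normal mode of a
massless scalar field on four dimensional AdS gives rise to exact time--periodic
solutions of the coupled Einstein equations. In particular, there are
arbitrarily small non stationary perturbations of AdS that never collapse. For
the remaining modes and dimensions, Theorem~\ref{main} reduces the question to
the non vanishing of explicit integrals.

Three questions are left open. Amplitudes forming a set of positive measure
would require a weaker arithmetic condition than~\eqref{dio}, as in~\cite{BB}.
We have not shown that a single solution is of class $C^\infty$. Nor have we
addressed the stability of the solutions, for which~\cite{MR} gives numerical
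evidence.

\end{document}
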